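\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\sk}{\mathsf k}
\newcommand{\sa}{\mathsf a}
\newcommand{\sd}{\mathsf d}
\newcommand{\sj}{\mathsf j}
\newcommand{\sw}{\mathsf s}
\newcommand{\bx}{\mathsf b}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\title{Stability of the 111 interface in the quantum XXZ model\\ at positive temperature}
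\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spin 1/2 XXZ Heisenberg ferromagnet on $\Z^3$ with sufficiently large anisotropy has equilibrium states with a rigid 111 interface at all sufficiently low positive temperatures. For large anisotropy this settles a conjecture of Nachtergaele. At zero temperature the position of the interface is a continuous parameter and its excitations are gapless. As part of the proof we bound the entropy of these excitations from above and below, and find that it is largest when a lattice plane is about half filled. This entropy pins the interface. The proof is a Peierls argument that uses neither a uniform spectral gap nor reflection positivity.

\medskip\noindent{\bf MSC numbers:} 82B10, 82B24, 82D40
\end{abstract}

\section{Introduction and main results}

A domain wall marks a definite place in a magnet only if thermal motion does not make it wander. Whether it wanders depends on its orientation relative to the lattice. For a diagonal wall the classical energy has very many minimizers, so that even weak quantum effects can decide the matter. We show that they keep the diagonal wall of a uniaxial ferromagnet flat.

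The model is the spin 1/2 XXZ ferromagnet on $\Z^3$, with formal Hamiltonian
\begin{equation}\label{xxz}
H=-\sum_{\{x,y\}:|x-y|=1}\Big[\Delta^{-1}\big(S^{(1)}_xS^{(1)}_y+S^{(2)}_xS^{(2)}_y\big)+S^{(3)}_xS^{(3)}_y\Big].
\end{equation}
Here $\Delta=(q+q^{-1})/2$ with $0<q<1$. The 111 planes are the level sets of $l(x)=x^1+x^2+x^3$.

For large $\Delta$ there are low-temperature states with a rigid 100 interface \cite{BCF}, like those found by Dobrushin in the Ising model \cite{Dob}. The 111 interface of the Ising model is rough: Laslier and Lubetzky have recently shown that at low temperature it scales to a Gaussian free field \cite{LL}. The XXZ model does have ground states with a rigid 111 interface \cite{ASW}, but their excitations are gapless \cite{KN,Mat}. Bolina, Contucci, Nachtergaele and Starr \cite{BCNS} bounded the gap in a region of size $R$ by $O(R^{-2})$, and left stability at positive temperature as an open problem. Caputo and Martinelli proved the matching lower bound \cite{CM1,CM2}. Nachtergaele \cite{Nac} conjectured that a 111 interface state exists at low temperature, and noted that the standard expansions cannot apply because they need a gap. The closest result we know of is the rigidity of the 111 interface in the Falicov--Kimball model \cite{DMN}, where quantum corrections give a positive energy to a step.

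\medskip\noindent{\bf Main Result:} {\em There is $\Delta_0$ such that for every $\Delta>\Delta_0$ there are $\beta_0,c>0$ with the following property. For every $\beta>\beta_0$ the model \eqref{xxz} has a $\beta$-KMS state $\omega$, invariant under the translations parallel to the 111 planes, such that
\begin{equation}\label{main}
\omega(S^{(3)}_x)\ge \tfrac12-e^{-c\beta}\quad\text{if } l(x)>\beta^4,\qquad
\omega(S^{(3)}_x)\le -\tfrac12+e^{-c\beta}\quad\text{if } l(x)<-\beta^4 .
\end{equation}}

The translates of $\omega$ in the 111 direction therefore give infinitely many equilibrium states that are not translation invariant. We prove \eqref{main} uniformly in the volume, for the boundary conditions described in Section 2. The width $\beta^4$ is surely far from optimal, and we do not treat all $\Delta>1$.

The mechanism is entropic. The interface ground states are indexed by an angle and by a real height. The fractional part of the height is the filling factor $\nu$ of the interface plane. A step from one plane to the next can be spread out, and so costs arbitrarily little energy. However, the excitations have dispersion close to $q^2D(\nu)|k|^2$, where $D$ is the diffusion coefficient of an exclusion process in that plane. Their contribution to $\log Z$ per unit area is proportional to $1/(q^2\beta D(\nu))$. We show that $D$ has its only minimum at $\nu=1/2$. A step passes through all filling factors. It should thus have width of order $\xi=q^2\beta$, and it lowers $\log Z$ by an amount of order one per unit length.

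To turn this into a Peierls estimate we have to cut the system along a contour, shift the inside, and join the pieces again. The cost must be much less than one per unit length, while the naive cost is of order $\beta$. We measure the local ground state on one side of the cut and damp the excitations smoothly on the other side. The measured angle can then be discarded, because the path integral has positive weights.

Selection by spin-wave entropy is a form of order by disorder \cite{Vil}. It has been proved for classical and large-spin models by chessboard estimates \cite{BCK,BCS}, which are not available here. Our use of Neumann and Dirichlet boxes follows the work on the free energy of the isotropic ferromagnet \cite{CGS,Kli}. The variational formula for $D$ comes from the theory of non-gradient lattice gases \cite{Spo}. The shift of the inside of a contour is Dobrushin's. Coarse-grained Peierls arguments of a similar kind are used for Kac models \cite{CP}, and the bound on the cost of a step is the one of Modica and Mortola \cite{Mod}. Lemmas \ref{basic}(d) and \ref{frame} adapt the post-selection and de Finetti techniques of \cite{CKR,CKMR}.

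Section 2 fixes the geometry and collects basic inequalities. Section 3 compares states of low energy with product states, and Section 4 bounds the free energy of a cell. Contours are defined in Section 5. Their probability is bounded in Section 6, which ends with the proof of the Main Result. Section 7 contains the facts about the exclusion process in one plane that are used in Section 4.

\section{Interface states of the XXZ model}

We write $x=(u,l)$ with $u=(x^1,x^2)$ and $l=l(x)$. The sets $\{u\}\times\Z$ are called \emph{sticks}, and a subset of $\Z^2$ is identified with its union of sticks. Raising $l$ by one is a symmetry that maps each stick to itself. The bonds are the pairs $b=(x,y)$ with $y=(u+a,l+1)$, $a\in\{0,e_1,e_2\}$. An \emph{edge} is a pair of sites in one plane that differ by one of
\[
v_1=e_1,\qquad v_2=e_2-e_1,\qquad v_3=-e_2 .
\]
We put $|p|_*^2=\sum_i(p\cdot v_i)^2$ for $p\in\R^2$.

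Let $\eta_x=\frac12-S^{(3)}_x$. A bond is a \emph{kink} if $\sk_b=\eta_x(1-\eta_y)$ equals 1, an \emph{antikink} if $\sa_b=\eta_y(1-\eta_x)$ equals 1, and \emph{broken} in either case. With $\sj_b=S^+_xS^-_y+S^-_xS^+_y$, put
\[
\sd_b=q^2\sk_b+\sa_b,\qquad h_b=\sd_b-q\sj_b=\ket{\psi_q}\bra{\psi_q},\qquad \psi_q=q\ket{10}-\ket{01}.
\]
We have
\begin{equation}\label{calib}
\sd_b=\tfrac{1+q^2}2(\sk_b+\sa_b)-\tfrac{1-q^2}2(\eta_x-\eta_y),
\end{equation}
and the last terms cancel in the bulk. So $\sum_bh_b$ is $(1+q^2)$ times \eqref{xxz}, up to boundary fields and a constant. We take $\sum_bh_b$ as the Hamiltonian, which only rescales $\beta$. We write $H_S$ for the sum over the bonds inside $S$.

For $\zeta\in\mathbb C\cup\{\infty\}$ let $\ket\zeta$ be the unit vector proportional to $\ket0+\zeta\ket1$. The states $\Omega_z=\bigotimes_x\ket{q^{l(x)}z}$ are annihilated by every $h_b$. Let $\rho_l$ be the density of $\Omega_z$ in plane $l$, let $\chi_l=\rho_l(1-\rho_l)$, and let $\mu(z)=\log|z|/\log(1/q)$. Let $n^z_x$ be the projection orthogonal to $\ket{q^{l(x)}z}$. We call $n_x^z=1$ a \emph{flip}, and $\sigma_x^\mp$ removes or creates it.

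Let $\eta^0_l=1[l\le0]$. The \emph{height} of a stick is $m_u=\frac12+\sum_l(\eta_{u,l}-\eta^0_l)$. Its mean $m(z)$ in $\Omega_z$ satisfies
\begin{equation}\label{mz}
\begin{gathered}
m(1)=0,\qquad m(z/q)=m(z)+1,\qquad \tfrac{d}{dt}m(e^t)=2\textstyle\sum_l\chi_l,\\
m(z)=\rho_0-\tfrac12+O(q)\quad\text{if }|\mu|\le\tfrac12 .
\end{gathered}
\end{equation}
Thus half filling corresponds to integer mean height. We put $V(m)=\dist(m,\Z)^2$.

\paragraph{Scales and constants.} We use
\[
K=\beta^\delta,\quad g=\log^2\beta,\quad Y=K^{10},\quad \ell=K\sqrt\beta,\quad \xi=q^2\beta,\quad L=M\xi,\quad J=L/\ell .
\]
All horizontal lengths are rounded to powers of 2. The plane $\Z^2$ is tiled by \emph{blocks} $B$ of side $L$, and these by \emph{cells} $Q$ of side $\ell$.

The numbers $\delta,\kappa$ (small) and $C_0$ (large) are absolute. The parameters $\theta,\delta_1,A^{-1},M^{-1},\eps,q,\beta^{-1}$ are then chosen small, in this order. Constants $C,c$ do not depend on these parameters. Constants $C_q$ may depend on all but $\beta$, and we absorb factors $C_q\log\beta$ in $g$. We take $\delta$ so small that every factor $K^C$ below is at most $\beta^{0.01}$. The symbol $o(1)$ refers to $\beta\to\infty$. A quantity is \emph{negligible} if it is smaller than every power of $1/\beta$, and we omit such terms from inequalities.

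Let $\bar\Omega_z$ be $\Omega_z$ with the factors at $|l|>Y$ replaced by $\ket{\eta_l^0}$. Its bond energies are negligible if $|\mu(z)|\le Y/2$. Our finite volumes are $\Lambda\times[-N,N]$, where $\Lambda$ is a square made of blocks. The Hamiltonian is the partial expectation of the sum of all $h_b$ touching the volume, with the outside in the state $\bar\Omega_1$. When convenient, we extend a state to the outside by $\bar\Omega_1$.

In Sections 2--4 all states are supported on configurations equal to 1 below and 0 above an interval of at most $3\beta^5$ planes. We regard $H_S$ as acting on a window of $\beta^6$ planes with free ends, centred on this interval.

For each cell fix a smooth weight $\varphi_Q\ge0$, supported in the central square of side $\ell/2$, with $\sum\varphi_Q=1$, $\varphi_Q\le C\ell^{-2}$ and $|\nabla\varphi_Q|\le C\ell^{-3}$. These weights are translates of one another. Put $m_Q=\sum_u\varphi_Q(u)m_u$, except that $m_Q=0$ for cells outside $\Lambda$. A cell is \emph{calm} if
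\[
\sum_{b\text{ touching }Q}\sd_b\le20C_0q^2|Q| .
\]
Then at most $C|Q|$ of its bonds are broken, and at least half of its sticks contain no antikink.

\paragraph{Basic inequalities.} Let $\tau_{xy}$ exchange two sites of a plane, and put $\sw_{xy}=1-\tau_{xy}$. For any operator $0\le F\le1$, writing $1=\sw_{xy}+\tau_{xy}$ gives
\begin{equation}\label{transfer}
F\le4\sw_{xy}+2\tau_{xy}F\tau_{xy}.
\end{equation}

\begin{lemma}\label{basic}
Let $S$ be a rectangle of bounded aspect ratio with longer side $r\le\beta$, and let $P_S$ project onto $\ker H_S$.
\begin{itemize}
\item[(a)] The sum of $\sw_e$ over the edges in $S$ is at most $8q^{-2}H_S$. For $u,u'\in S$ we have $\sum_l\sw_{(u,l),(u',l)}\le gH_S$.
\item[(b)] On any interval of planes, $H_{\{u\}}\ge\frac14\sum\sa_b-q^2$. For two adjacent sticks, $\sum\sd_b\le C(H_{\{u,u+e_i\}}+q^2)$. The terms $q^2$ can be dropped if both end planes are frozen to the same value.
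\item[(c)] $1-P_S\le gr^2H_S$.
\item[(d)] Suppose $0\le O\le a+a'H_S$, and that the expectation of $O$ in $\Omega_z$ is negligible uniformly in $z$. Then $O\le2(agr^2+a')H_S$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $y$ be a common neighbour of $x$ and $x'$. Two configurations exchanged by $\tau_{xx'}$ are one jump away from the same configuration. Hence $\sw_{xx'}\le2q^{-2}(h_{xy}+h_{x'y})$, which gives the first claim. For any path of edges from $x$ to $x'$ we have $\|\sw_{xx'}\psi\|\le2\sum_e\|\sw_e\psi\|$. Average over random paths that spread out linearly from both ends, so that $\sum_e{\rm Prob}(e\in\text{path})^2\le C\log(2r)$. The Schwarz inequality gives the second claim.

(b) We have $\sa_b\le2h_b+2q^2\sk_b$. Along a stick $|\sum\sk_b-\sum\sa_b|\le1$, and the difference vanishes if the ends agree. This gives the first claim, and bounds the number of broken bonds within a stick by $C(H_{\{u\}}+1)$. Let $u'=u+e_i$. A kink from $(u,l)$ to $(u',l+1)$ requires a kink within $u'$, or else $\eta_{u,l}(1-\eta_{u',l})=1$. By \eqref{transfer} the latter is at most $4\sw+2\eta_{u',l}(1-\eta_{u,l})$. The last product requires a kink within $u$ or an antikink from $(u,l-1)$ to $(u',l)$. So the number $\sk$ of kinks between the sticks obeys $\sk\le C(q^{-2}H+1)+Cq^2\sk$, without the 1 if the ends agree. The claim follows for small $q$.

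(c) Theorem 1.1 of \cite{CM2} states, in our notation, that
\[
1-P_S\le \frac{C_q}{|S|}\sum_{u,u'\in S}\sum_lh_{(u,l),(u',l+1)},
\]
uniformly in $|S|$, in the height of the window and in the particle number. Since $h_{x,y}\le2h_{x',y}+C\sw_{xx'}$, (c) follows from (a).

(d) There is one ground state $\psi_n$ for each particle number $n$. The particle number has a log-concave law in $\Omega_z$, so each $n$ is its most likely value for some $|z|$. Averaging over the phase of $z$ shows that $\ket{\psi_n}\bra{\psi_n}$ is at most $\beta^C$ times a mixture of states $\Omega_z$. Hence $P_SOP_S$ is negligible. Now use $O\le2P_SOP_S+2(1-P_S)O(1-P_S)$ and (c).
\end{proof}

\section{Approximation by product states}

The first lemma estimates $z$ by measuring a set $P$ of sticks, which we call a \emph{probe}. It is essential that the error is linear in the energy. Let $d(\zeta,\zeta')$ be the norm distance between the projections onto $\ket\zeta$ and $\ket{\zeta'}$. A superscript $Y$ on a height means that only the planes $|l|\le Y$ are counted.

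\begin{lemma}\label{frame}
Let $P\subset S$, where $S$ is a square of side at most $8\ell$, and let $g^3\le|P|\le\ell^2$. There is a measurement on $P\times[-Y,Y]$, with outcomes $z$ and effects $E_z$, such that for all $u\in S\setminus P$
\begin{equation}\label{fr1}
\int E_z\otimes\sum_{|l|\le Y}n^z_{u,l}\le K^C\big(|P|^{-1}+H_S\big).
\end{equation}
If $Q\subset S$ and $\varphi_Q$ vanishes on $P$, the same bound holds for $\int E_z\otimes(m^Y_Q-m^Y(z))^2$. In the state $\Omega_{z'}$ we have $\max_{|l|\le Y}d(q^lz,q^lz')\le2g|P|^{-1/2}$, except with negligible probability.
\end{lemma}

\begin{proof}
In each plane measure the total spin $j$ of the probe, and then a direction $\zeta_l$ with the coherent states of spin $j$. Let $z$ minimize $\max_ld(q^lz,\zeta_l)$. In $\Omega_{z'}$ the variable $\zeta_l$ has density proportional to $(1-d(\zeta_l,q^lz')^2)^{|P|}$. This proves the last claim.

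Let $x=(u,l)$, let $\vec\sigma_x$ be its Pauli matrices, and let $\vec J$ be the total spin of the probe in plane $l$. The mean of the measured unit vector is $\vec J/(j+1)$. So the flip relative to $\zeta_l$ averages to $\frac12(1-\vec\sigma_x\cdot\vec J/(j+1))$. The average $\bar\sw$ of $\sw_{xx'}$ over the probe equals $\frac12-\vec\sigma_x\cdot\vec J/|P|$. Since $\vec\sigma_x\cdot\vec J\in\{j,-j-1\}$, the first operator is at most $2/|P|+2\bar\sw$. By Lemma \ref{basic}(a) we obtain \eqref{fr1} with $\zeta_l$ in place of $q^lz$.

The energy of the product state $\ket{\zeta_l}\ket{\zeta_{l+1}}$ is at least $q^2d(q\zeta_l,\zeta_{l+1})^2$. As an operator inequality, it is at most $2h_b$ plus $C$ times the two flips relative to $\zeta_l,\zeta_{l+1}$, where $b$ is the bond of stick $u$ between these planes. So the square of $\alpha=\max_ld(q\zeta_l,\zeta_{l+1})$ also obeys the bound \eqref{fr1}.

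It remains to find $z$ with $\max_ld(q^lz,\zeta_l)\le C_q\alpha$. We may assume that $\alpha$ is small. Choose $q^{l}z=\zeta_l$ at the first $l$ with $|\zeta_l|\le1$, or at the last plane if there is none. Going up from there, multiplication by $q$ contracts the coordinate $\zeta$. Going down, division by $q$ contracts $1/\zeta$. The errors therefore sum geometrically. This proves \eqref{fr1}.

Finally, $\eta_x-\rho_l=\sqrt{\chi_l}(\sigma_x^++\sigma_x^-)+(1-2\rho_l)n_x^z$. Hence in each plane the square of $\sum\varphi_Q(\eta_x-\rho_l)$ is at most $C\sum\varphi_Qn^z_x+C\ell^{-2}$. This gives the claim about heights.
\end{proof}

Next we bound the defects far from the interface. Let $f_u$ be the number of planes $l$ with $|l|\ge Y/4$ and $\eta_{u,l}\ne\eta^0_l$. From now on $r=\sqrt\beta K^{-2}$.

\begin{lemma}\label{far}
Suppose a state is supported on configurations in which $Q$ is calm and $|m_Q|\le1$. Then $\av{f_u}\le Cg\av{H_Q}$ for $u\in Q$. The sum of $\av{f_u}$ over any row or column of sticks of $Q$ is at most $Cgr\av{H_Q}$.
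\end{lemma}

\begin{proof}
Let $o_u$ count the planes with $|l-m_u|\ge g$ and $\eta_{u,l}\ne1[l<m_u]$. For adjacent sticks $e=\{u,u'\}$ let $b_e$ be the number of planes in which they differ. By Lemma \ref{basic}(b) and (d),
\[
1[o_u>0]\le2gH_{\{u\}},\qquad (b_e-g)_+\le C_qgH_e .
\]
If $u'$ contains no antikink, then $o_u\le2\sum b_e$, summed along any path from $u$ to $u'$. Average over such $u'$, which make up half of $Q$, using paths with one corner. This gives
\[
\sum_{u\in Q}o_u\le C\ell g\sum_u1[o_u>0]+C\ell\sum_e(b_e-g)_+,\qquad\text{so}\qquad \sum_u\av{o_u}\le g^3\ell\av{H_Q}.
\]
Now $(m_u-m_{u'}-g-2)_+\le\sum_l\eta_{u,l}1[l>m_{u'}+g+1]$. Apply \eqref{transfer} to each term, exchanging $(u,l)$ with $(u',l)$. For $u,u'$ in a square $S$ we get
\[
(m_u-m_{u'}-g-2)_+\le4gH_S+2o_{u'} .
\]
Write $m_u-m_Q=\sum_{u'}\varphi_Q(u')(m_u-m_{u'})$, and join $u$ to $u'$ by $CK^9$ steps of length at most $r_1=\sqrt\beta K^{-8}$ along a straight line. When $u$ is uniform in $Q$, the intermediate points have density at most $C/|Q|$. Since $CgK^9$ is much less than $Y$, and $f_u\le o_u+(|m_u|+g+1-Y/4)_+$, we find
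\[
\sum_{u\in Q}\av{f_u}\le C\frac{\ell}{r_1}\big(gr_1^2+g^3\ell\big)\av{H_Q}\le Cg\ell r_1\av{H_Q}.
\]
Finally, divide $Q$ into squares $S$ of side $r$. By \eqref{transfer}, $f_u\le4gH_S+2f_{u'}$ for $u,u'\in S$. Averaging over $u'$ gives $\av{f_u}\le4g\av{H_S}+CgK^{-3}\av{H_Q}$. Both claims follow, since $\ell K^{-3}=r$.
\end{proof}

The last lemma of this section needs a constant that is independent of $q$.

\begin{lemma}\label{grad}
Let $Q,Q'$ be adjacent cells, each calm or outside $\Lambda$. Then
\[
\av{\min(1,|m_Q-m_{Q'}|)^2}\le Cq^{-2}\av{H_{Q\cup Q'}}+C\ell^{-2}.
\]
\end{lemma}

\begin{proof}
We have $X=m_Q-m_{Q'}=\sum_e\phi_e(\eta_x-\eta_{x'})$, a sum over parallel edges $e=\{x,x'\}$ with $|\phi_e|\le C/\ell$. An exchange along an edge changes $X$ by at most $C\ell^{-3}$. Let $F$ be $X$ truncated to $[-1,1]$, and let $b\le C\ell^2$ be the number of these edges with $\eta_x\ne\eta_{x'}$. In $\av{F(\eta_x-\eta_{x'})}$ pair each configuration with its image under $\tau_e$. The Schwarz inequality gives
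\[
\av{F^2}\le\av{FX}\le C\ell^{-1}\Big\langle\sum_e\sw_e\Big\rangle^{1/2}\av{F^2b}^{1/2}+C\ell^{-4}\av b .
\]
Now use Lemma \ref{basic}(a). If $Q'$ lies outside $\Lambda$, apply the same argument to the state extended by $\bar\Omega_1$. There $b\le C\ell^2$ except with negligible probability, and the smoothed height of $Q'$ has mean zero and variance at most $C\ell^{-2}$.
\end{proof}

\section{Bound on the free energy of a cell}

The function $D(\nu)$ is defined in Section 7, where we show that $D(\nu)\ge D(\frac12)+c(\nu-\frac12)^2$. Put
\[
\Sigma=\frac{\pi}{24\sqrt3}\,\frac{\ell^2}{\xi D(1/2)} .
\]
We will use Weyl's law. On a square of area $a$, the number of Neumann or Dirichlet eigenvalues of $\int|\nabla f|_*^2$ below $\lambda$ is asymptotic to $a\lambda/(4\pi\sqrt3)$ as $a\lambda\to\infty$. So $\Sigma$ is, to leading order, the logarithm of the partition function of free bosons in $Q$ with dispersion $q^2D(\frac12)|k|_*^2$.

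\begin{theorem}[Upper bound]\label{upper}
Let $I\subset\R$ be an interval. Let $\mathcal H_I$ be spanned by the configurations over $Q$ that have $m_Q\in I$ and equal 1 below and 0 above a fixed interval of at most $\beta^5$ planes. For $\beta/2\le\beta'\le\beta$, the compression of $H_Q$ to $\mathcal H_I$ satisfies
\[
\log\Tr e^{-\beta'H_Q}\le\frac\beta{\beta'}\Big(1+C\eps-c\inf_IV\Big)\Sigma .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: a rough count.} Let $S$ be a square of side $s\le\ell$. The projections $P_{S'}$ for the dyadic subsquares $S'$ of $S$, down to single sticks, commute with each other and with all $H_{\{u\}}$. A joint eigenspace is labelled by the tree $\mathcal T$ of squares with $P_{S'}=0$. There are at most $4|\mathcal T|+1$ maximal squares outside $\mathcal T$, each with at most $\beta^C$ ground states. By Lemma \ref{basic}(b), $\Tr e^{-\lambda H_{\{u\}}}\le\beta^C$ for a suitable $\lambda=C\log\beta$. Hence, for $\lambda'$ a larger multiple of $\log\beta$,
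\[
\Tr\exp\Big(-\lambda\sum_uH_{\{u\}}-\lambda'\sum_{S'}(1-P_{S'})\Big)\le\beta^C .
\]
By the Gibbs variational principle and Lemma \ref{basic}(c), the entropy of any state $\Gamma$ on $S$ obeys
\begin{equation}\label{rough}
\Ent(\Gamma)\le g^2\big(1+s^2\av{H_S}\big).
\end{equation}
Dividing $Q$ into squares of side about $\sqrt\beta/(4g)$ gives $\Ent(\Gamma)\le\frac\beta4\av{H_Q}+Cg^4K^2$ on $Q$.

Fix the particle number, and shift so that the average height is in $[-1,1]$. Let $\Gamma$ be the uniform mixture of the first $j$ eigenvectors, and let $E$ be the larger of $1/\beta$ and the $j$th eigenvalue. It suffices to bound $\log j-\beta'E$ as in the theorem. Indeed, the sums of $1/j$ and over particle numbers contribute only a factor $\beta^C$. By the last estimate we may assume $E\le K^3/\beta$.

\emph{Step 2: reduction to a dilute gas.} Consider a square of side $r$ and the event that $\eta_{u,l}\ne1[l<m_{u'}]$ for some $u,u'$ in it and some $l$ with $|l-m_{u'}|\ge g$. By Lemma \ref{basic}(d) its indicator is at most $2gr^2$ times the energy of the square. Cover $Q$ by overlapping squares. With probability $1-O(g/K)$ none of these events occurs. Then all heights are within $CgK^3$ of each other, and all $f_u$ vanish.

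Divide $Q$ into \emph{tiles} of side $g\sqrt\beta$. Among the tiles off the support of $\varphi_Q$, take as probe $P$ the one of least energy. Then $\av{H_P}\le Cg^2E/K^2$. So $\Pi_P=1[H_P\le g^3E/K^2]$ has probability $1-o(1)$, and \eqref{rough} gives $\log\Tr\Pi_P\le Cg^7K=o(\Sigma)$.

Measure $z$ as in Lemma \ref{frame}. From now on, sites are those with $|l|\le Y$ in the other tiles, and $n$ is the number of flips among them. Its mean is at most $K^C$. So with probability $1-o(1)$ we have $n\le n_0:=K^{C}$, for a larger exponent, and $z$ is \emph{admissible}: $|\mu(z)|\le Y/2$ and $\dist(m(z),I)\le\eps$.

Fix an admissible $z$. After a rotation we may assume $z>0$. Let $U$ be the finite set in Lemma \ref{flows}. Put $\Pi=1[n\le n_0]$ and
\[
\mathsf N_2=\sum_{x\neq y}n^z_xn^z_y\,1[n\le n_0+|U|],
\]
summed over pairs in one tile at distance at most $1+{\rm diam}\,U$. Apply \eqref{transfer}, moving $x$ to an arbitrary site $x'\ne y$ of a square of side $\beta^{1/4}$ in its plane. Averaging over $x'$ gives $\mathsf N_2\le K^C(\beta^{1/2}H'+\beta^{-1/2})$, where $H'$ is the energy inside the tiles other than $P$. The mean of $H'$ is at most $E$, so the mean of $\mathsf N_2$ is at most $K^C\beta^{-1/2}$.

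\emph{Step 3: comparison with free bosons.} Regard flips as hard-core bosons. For a one-particle operator $t$ let $\hat t$ be its second quantization. We bound three such operators on the range of $\Pi$.

First, $\ket{\Omega_z}\bra{\psi_q}$ on a bond equals a linear combination of $\sigma_x^-$ and $\sigma_y^-$, up to terms that vanish unless both sites are flipped. Summing over the bonds within sticks gives $\Pi\hat t_{\rm v}\Pi\le2H'+C\mathsf N_2$, where
\[
t_{\rm v}(\phi)=q^2\sum_{u,l}\rho_l(1-\rho_{l+1})\Big|\frac{\phi(u,l)}{\sqrt{\chi_l}}-\frac{\phi(u,l+1)}{\sqrt{\chi_{l+1}}}\Big|^2 .
\]
We have $\rho_l(1-\rho_{l+1})\ge\max(\chi_l,\chi_{l+1})$, and $\chi_l$ decays geometrically away from $\mu$. By the discrete Hardy inequality, $t_{\rm v}\ge1/C_q$ on the orthogonal complement of the functions $\phi(u)\sqrt{\chi_l}$.

Second, $(\sigma_x^+-\sigma_{x'}^+)(\sigma_x^--\sigma_{x'}^-)=\sw_{xx'}+2n^z_xn^z_{x'}$ for two sites of a plane. Average this over the pairs in each square of a grid of side $\beta^{0.45}$. The number of flips orthogonal to the functions constant on these squares is then at most $g\beta^{0.9}H'+Cn_0^2\beta^{-0.9}$. Let $\mathsf P$ project onto the functions $\phi(u)\sqrt{\chi_l}$ with $\phi$ constant on these squares, and put $t_0=\beta^{-0.95}(1-\mathsf P)$. The two estimates show that the mean of $\Pi\hat t_0\Pi$ is $o(1/\beta)$.

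Third, shift the labelling of the planes so that $|\mu|\le\frac12$. Let $\mathcal L=\{0\}$ if $|\mu|\le\frac14$, and $\mathcal L=\{0,{\rm sgn}\,\mu\}$ otherwise. Lemma \ref{flows} applies to the planes in $\mathcal L$. Put $D_l=D(\rho_l)-\eps$ and $\chi=\sum_l\chi_l$. The other planes carry a fraction $O(q)$ of $\chi$. If $\mathcal L$ has two elements, both densities are within $O(\sqrt q)$ of 0 or 1, and $D(0)=D(1)$. By \eqref{mz},
\begin{equation}\label{Dbar}
\bar D:=\sum_{l\in\mathcal L}D_l\chi_l/\chi\ge D(\tfrac12)+c\inf_IV-C\eps .
\end{equation}

Fix $l\in\mathcal L$ and let $T^i_u$ be the translate by $u$ of $\ket{\Omega_z}_U\bra{\gamma^i}$, with $\gamma^i$ from Lemma \ref{flows}. Let $\vartheta$ be a smooth probability density on $\R^2$ of range $s=\beta^{0.4}$. Below, $y$ runs over the real points of the tiles at distance at least $2s$ from their boundaries. By Jensen's inequality and Lemma \ref{flows}(iii),
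\begin{equation}\label{jensen}
q^2\sum_{l\in\mathcal L}D_l\sum_i\int\Big\|\sum_u\vartheta(y-u)T^i_u\psi\Big\|^2dy\le(1+o(1))\av{\psi,H'\psi}.
\end{equation}
Insert $1[n<n_0]$ on the left inside the norm, and expand
\[
T^i_0=\sum_{A}\hat\gamma^i(A)\,\sigma_A^-\prod_{x\in U\setminus A}(1-n^z_x),\qquad\sigma^-_A=\prod_{x\in A}\sigma^-_x .
\]
We estimate the contributions to the integrated squared norm.

Replacing the product by 1 leaves terms $\sum_u\vartheta(y-u)\psi_u$ in which $\psi_u$ has a flip at a fixed displacement from $u$. At most $n_0$ of these vectors are nonzero on any configuration of flips. So these terms contribute at most $C_qn_0s^{-2}\av{\mathsf N_2}$.

For the terms with $|A|\ge2$, sum by parts using Lemma \ref{flows}(i). The derivative of $\vartheta$ gives a factor $1/s$, and they contribute at most $C_qs^{-2}\av{\mathsf N_2}$.

For $|A|=1$, expand $\vartheta$ to first order and use Lemma \ref{flows}(i) and (ii). The remainder contributes at most $C_qn_0s^{-4}$. The main term is the second quantization of
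\[
t_1(\phi)=q^2\sum_{l\in\mathcal L}D_l\int|\nabla(\vartheta*\phi_l)|_*^2\,dy,\qquad\phi_l=\phi(\cdot,l).
\]
All three errors have mean $o(1/\beta)$. Hence, for $t=t_0+t_1$, the mean of $\Pi\hat t\,\Pi$ over admissible outcomes is at most $(1+2\eps)E$.

\emph{Step 4: counting.} By Markov's inequality, with probability at least $\eps$ the outcome is admissible, $n\le n_0$ and $\hat t\le(1+4\eps)E$. Sandwich the corresponding effect between $\Pi_P$ and the projection onto $\eta=\eta^0$ for $|l|>Y$ outside $P$. Its expectation in $\Gamma$ is still at least $\eps/2$. Since $\Gamma\le1/j$, taking the trace gives
\[
\log j\le o(\Sigma)+\beta'E+\sup_z\sum_i-\log\Big(1-e^{-\beta'\lambda_i/(1+4\eps)-1/n_0}\Big),
\]
where the $\lambda_i$ are the eigenvalues of $t$. Those above $\beta^{-0.97}$ are negligible.

On the spectral subspace below $\beta^{-0.97}$ we have $\|(1-\mathsf P)\phi\|=o(\|\phi\|)$. Put $F=\vartheta*\sum_{l\in\mathcal L}(D_l/\bar D)\sqrt{\chi_l/\chi}\,\phi_l$. Since $s\ll\beta^{0.45}$, we have $\int|F|^2dy=(1+o(1))\|\phi\|^2$. The Schwarz inequality gives $t(\phi)\ge q^2\bar D\int|\nabla F|_*^2dy$. By the min-max principle, the $\lambda_i$ are at least $(1-o(1))q^2\bar D$ times the Neumann eigenvalues of the reduced tiles.

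Each tile has area $g^2\beta$. Any bounded number of its lowest modes contributes $O(\log n_0)=o(g^2)$. Weyl's law and \eqref{Dbar} complete the proof.
\end{proof}

\begin{theorem}[Lower bound]\label{lower}
Freeze the boundary sticks of $Q$ in the state $\bar\Omega_1$, and the planes $|l|>Y$ to $\eta^0$. Then $\log\Tr e^{-\beta H_Q}\ge(1-C\eps)\Sigma$.
\end{theorem}

\begin{proof}
Divide $Q$ into squares of side $s=a\sqrt\xi$, with $a$ large but independent of $\beta$, and freeze their boundaries too. Let $\phi_1,\dots,\phi_k$ be orthonormal smooth functions with compact support in the unit square. Choose them to approximate the first Dirichlet eigenfunctions and to diagonalize the Dirichlet form, with values $\lambda_i$. With $F_u$ from Lemma \ref{corr}, put
\[
X_i=\frac1{s\sqrt\chi}\sum_u\Big(\phi_i(u/s)\,m_u+\frac1s\nabla\phi_i(u/s)\cdot F_u\Big).
\]
In the product measure given by $\bar\Omega_1$, the $X_i$ converge with all moments to independent standard Gaussians as $s\to\infty$.

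For a function $f$ of the configuration, the energy of $f\bar\Omega_1$ is $q^2\sum_b\Ex[\sk_b(\nabla_bf)^2]$ up to a negligible term. Here $\nabla_bf$ is the change of $f$ under the jump along $b$. Let $f$ be a polynomial in the $X_i$. By Taylor's formula, the law of large numbers and Lemma \ref{corr}, the limit of $s^2$ times this energy is at most
\[
q^2\big(D(\tfrac12)+\eps\big)\sum_i\lambda_i\,\Ex|\partial_if|^2 ,
\]
where the expectation is now Gaussian. The Hermite polynomials diagonalize this form, and its eigenvalues are those of free bosons. Apply the min-max principle to finitely many of them, and take tensor products over the squares. For $a$, $k$ and the number of polynomials large, Weyl's law gives the claim.
\end{proof}

\section{Contours}

\subsection{The interface and the bubbles}

The partition function is an integral over $\beta$-periodic trajectories $\eta_t$ with positive weights. Each jump has weight $q$, and time spent in a configuration is weighted by $\exp(-\int\sum_b\sd_b\,dt)$. The lateral boundary also induces single spin flips in the planes $|l|\le Y+1$, which we count as jumps.

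Extend the trajectory by $\eta^0$ outside the volume. A bond is \emph{active} if it is broken at some time. We also declare active all bonds with an endpoint outside $\Lambda$ in a plane $|l|\le Y$. Two bonds are connected if their dual faces meet. There is one infinite component of active bonds. This component, together with its history, is the \emph{interface} $\cI$. The finite components are the \emph{bubbles}. Sums over bonds include only those touching $\Lambda$.

A jump changes the status of the ten bonds next to it, and these lie in one component. By \eqref{calib}, the weight factorizes over the components, and the weight of a bubble does not depend on the phase around it. Thus the bubbles form a hard-core polymer gas. Erasing them leaves a trajectory $\eta^{\cI}_t$.

Let $A_b$ be the fraction of time during which $b$ is broken plus the number of changes of its status. For declared bonds add 1. Then $A_b\ge1$ for active $b$. Weighting a bubble by $e^{a\sum A_b}$ multiplies the hopping by $e^{10a}$ and lowers the energy of a broken bond by $a/\beta$. For fixed $a$ and small $q$, the resulting Hamiltonian is still at least $\frac14$ times the number of broken bonds. A bubble has a broken bond at all times, since otherwise it could not evolve. A bubble of shape $\mathcal B$ has at most $2^{|\mathcal B|}$ configurations. So its total weight, even with the extra factor $e^{\sum A_b}$, is at most
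\begin{equation}\label{poly}
e^{-\beta/4}\,2^{|\mathcal B|}e^{-(a-1)|\mathcal B|},
\end{equation}
where $a$ is as large as we like. The same argument bounds the weight of interfaces of a given shape, with a prefactor depending on $\Lambda$ and $\beta$.

By \eqref{poly} the cluster expansion for bubbles converges \cite{KP}. As $N\to\infty$, the law of $\cI$ tends to $w(\cI)e^{-\Phi(\cI)}/\hat Z$. Here $w$ is the weight of $\eta^{\cI}$, and $\Phi(\cI)$ is the sum of the cluster terms incompatible with $\cI$. The total weight $\hat Z$ is finite.

\subsection{Singular blocks and steps}

The definitions in this subsection refer to $\eta^{\cI}$. They apply to all blocks of $\Z^2$, including those outside $\Lambda$.

The \emph{action} of a set of bonds in a time interval is the number of jumps on them plus $\int\sum\sd_b\,dt$. Let $B^*$ be the union of $B$ and its eight neighbours. Let $\cA_B$ be the action in $[0,\beta]$ of the bonds within distance 2 of $B^*$.

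Mark the planes within distance 3 of a bond of $\cI$ that touches $B^*$. The maximal intervals of marked planes are the \emph{bands} of $B$. An unmarked plane is frozen to 0 or 1 over $B^*$. A band is a kink, an antikink or \emph{neutral}, according to the values just below and above it. It is \emph{essential} if it contains a bond of $\cI$ touching $B$. Let $n_B$ be the number of essential bands.

An essential band contains a chain of at least $cL$ active bonds, because $\cI$ is connected and infinite. Each of these bonds changes its status or is broken at all times. So an essential band has action at least $cL$, unless it is the one containing the declared bonds.

Divide $[0,\beta]$ into intervals of length between 1 and 2. A block is \emph{singular} if one of the following holds. Its type is the first one that applies.
\begin{itemize}
\item \emph{Tall}: $\cA_B>C_0\xi|B^*|$.
\item \emph{Hairy}: it has an essential neutral band.
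\item \emph{Stormy}: for some cell $Q\subset B$, the action of the bonds within distance 2 of $Q$ exceeds $C_0q^2|Q|$ in one of the time intervals.
\item \emph{Drifting}: for some cell $Q\subset B$ and some endpoint $t$ of a time interval, $|m_Q(t)-m_Q(0)|>1/K$.
\end{itemize}
An antikink on every stick of $B$ at all times gives action at least $\beta|B|$, and makes $B$ tall. So a block that is not tall has exactly one kink band and no antikink band. The total length of its bands is $O(\xi L^2)=o(\beta^4)$.

In a nonsingular block every cell is calm at all times. Within one time interval $m_Q$ changes by at most $C/\ell$. Let $\hat m_Q$ be $m_Q(0)$ rounded to a multiple of $1/K$. Then
\begin{equation}\label{static}
|m_Q(t)-\hat m_Q|\le3/K\quad\text{for all }t .
\end{equation}

Suppose there is no singular block within distance 6 of $B$, in units of blocks and in the maximum norm. Let $\hat B$ be the union of the blocks within distance 5. A row or column of cells of $\hat B$ is \emph{clean} if all its $\hat m_Q$ are within $0.2$ of one integer. Call $B$ \emph{good} if at most $J/100$ rows and columns of $\hat B$ are not clean, and
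\[
\sum_{Q\subset\hat B}V(\hat m_Q)\le\delta_1J^2 .
\]
Otherwise call $B$ \emph{stepped}. Clean rows cross clean columns, so they share their integer. This is the \emph{label} of the good block. For the same reason, good blocks within distance 5 have the same label. A good block outside $\Lambda$, or next to the outside, has label 0.

Around every singular or stepped block take all blocks within distance 6. For a tall block take all within distance $6+(\cA_B/\beta^4)^{1/4}$. The components of the resulting set, with diagonal neighbours counted as adjacent, are the \emph{contours}. All blocks outside the contours are good.

For a contour $\gamma$ let $|\gamma|$ be its number of blocks, and let $\gamma^k$ be the union of the blocks within distance $k$ of it. The blocks of $\gamma^1\setminus\gamma$ are its \emph{boundary blocks}. Those in one component of the complement of $\gamma$ form a connected set, so they have a common label. We call it the label of the component. We only consider contours whose unbounded component has label 0. If a block is not good with label 0, such a contour contains or surrounds it.

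The \emph{data} $\cD$ of a contour consist of:
\begin{itemize}
\item $\gamma$ and the types of its blocks;
\item $\lfloor\cA_B\rfloor$ for tall blocks;
\item one witnessing cell and time for each stormy or drifting block, with the sign of the drift;
\item the essential bands of the blocks of $\gamma^6$, with the frozen values next to them;
\item the $\hat m_Q$ in the nonsingular blocks of $\gamma^6$.
\end{itemize}
Put
\[
\cG=\kappa\sum_{\rm tall}\lfloor\cA_B\rfloor+c\kappa L\sum_{\rm hairy}(n_B-1)+\kappa C_0q^2\ell^2\,\#\{\text{stormy}\}+\beta K\,\#\{\text{drifting}\},
\]
where $cL$ is the lower bound on the action of an essential band, and let $\cG'=\cG+L\,\#\{\text{stepped}\}$.

\begin{lemma}\label{count}
We have $\cG'\ge cL|\gamma|$. For each fixed $c'>0$, the sum of $e^{-c'\cG'}$ over the data of all contours containing or surrounding a given block is at most $e^{-cc'L}$.
\end{lemma}

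\begin{proof}
The first claim is immediate from the definitions. There are at most $C^{|\gamma|}$ shapes. Consider the prisms $B\times[j\beta^4,(j+1)\beta^4)$, $B\subset\gamma^6$, that meet an essential band of $B$.

These prisms form a connected set. Indeed, $\cI$ is connected, and an excursion of $\cI$ into a component of the complement of $\gamma$ can be replaced by a walk along its boundary blocks. Each of these has one essential band, which overlaps those of its neighbours. The set contains a prism at bounded distance from height 0, over a boundary block of label 0.

There are at most $C(n_B+\cA_B/\beta^4)$ prisms over $B$. A connected set of $k$ prisms can be chosen in $C^k$ ways. Given the prisms, the bands over $B$ can be chosen in at most $\beta^{Cn_B}e^{C\cA_B/\beta^4}$ ways. For a tall block $n_B\le1+C\cA_B/L$. The witnesses give a factor $\beta^C$ per block, and the $\hat m_Q$ give $\beta^{CJ^2}=e^{o(L)}$ per block. All these factors are $e^{o(\cG')}$. The sums over $n_B$ and $\lfloor\cA_B\rfloor$ are geometric.
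\end{proof}

\subsection{Removing the bubbles over a contour}

The columns over $\gamma$ are infinite, so their bulk free energy has to cancel exactly. We arrange this with a weak repulsion of the interface from these columns.

Let $X$ be a finite set of sites over $\Lambda\setminus\gamma^6$. Let $d_X(b)$ be the distance from $b$ to $(\Lambda\times\Z)\setminus X$, and put $\lambda_b=e^{-\beta/10-d_X(b)}$. Multiply the weight of a trajectory by $\exp(-\sum\lambda_bA_b)$, summed over the bonds not touching $\gamma^3$. This is a change of the Hamiltonian, to $H^X$ say. It preserves the signs of the matrix elements, and does not affect bonds over $\gamma^2$. We use two sets $X$.

For the first, $X=(\Lambda\setminus\gamma^6)\times[-N,N]$. The free sites are those of $X$ and those over $\gamma^6\cap\Lambda$ in essential bands. The others are frozen as $\cD$ prescribes. Let $Z_N(\cD)$ be the modified weight of the trajectories with two properties. They satisfy the inequalities that witness the types of the singular blocks, and the cells of the nonsingular blocks in $\gamma^4$ are calm and obey \eqref{static} at all times.

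For the second, shift the part of $X$ over each component of the complement of $\gamma$ down by its label. Components with nonzero label do not touch the boundary of $\Lambda$. The free sites are those of the shifted set and $(\gamma^6\cap\Lambda)\times[-\beta^5,\beta^5]$. The others are frozen to $\eta^0$. Let $Z_N^\flat$ be the modified partition function.

\begin{lemma}\label{bulk}
The probability of a contour with data $\cD$ is at most $e^{o(\cG')}\liminf_{N}Z_N(\cD)/Z^\flat_N$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the modified partition function of the bubbles that flip only sites in $X$. It is the same for both sets $X$. Let $\Xi e^{-\Phi_X(\cI)}$ be its restriction to bubbles compatible with $\cI$.

The modification changes the weight of a shape by at most $\max\lambda_b$ times the bound \eqref{poly}, the maximum being over the shape. A shape that is not allowed comes within distance 1 of the complement of $X$ or surrounds one of its points. The cluster terms are monomials in the weights. They decay faster than $e^{-C|\text{cluster}|}$ for any fixed $C$, and carry a factor $e^{-\beta/5}$. Since $\log\lambda_b$ is Lipschitz in $b$,
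\begin{equation}\label{phi}
|\Phi_X(\cI)-\Phi(\cI)|\le\sum_{b\in\cI}\lambda_b .
\end{equation}

In $Z_N^\flat$, drop the bubbles that flip a site over $\gamma^6$, at the price of a factor $e^{|\gamma|}$. Since $A_b\ge1$ on $\cI$, the modification compensates \eqref{phi}, except on the bonds touching $\gamma^3$. There are at most $\beta^C|\gamma|$ of these. Hence $Z_N^\flat\le e^{2|\gamma|}\,\Xi\hat Z$.

Now let $\cI$ have data $\cD$. For large $N$ it contributes to $Z_N(\cD)$, together with any compatible bubbles in $X$. By \eqref{phi} this contribution is at least
\[
\Xi\,w(\cI)e^{-\Phi(\cI)}\exp\Big(-2\sum_{b\in\cI}\lambda_bA_b\Big).
\]
The sum of $A_b$ over a block $B$ is at most $C(\cA_B+YL)$. No boundary block lies in the neighbourhood of a tall block. So a block outside $\gamma$, at distance $k$ from it, has $\cA_B\le C\beta^4(1+k)^4$. As $N\to\infty$ the sum in the exponent is therefore $o(\cG')$. Fatou's lemma gives the result.
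\end{proof}

\subsection{From trajectories to states}

Let $\mathcal K$ be the span of the configurations allowed in $Z_N(\cD)$ at any one time. For each singular block we insert the exponential of one functional:
\begin{itemize}
\item tall: $\kappa\cA_B$;
\item hairy: $\kappa$ times the action in the essential neutral bands over $B^*$;
\item stormy: $\kappa$ times the witnessing action;
\item drifting: $\pm\ell^2(m_Q(t)-m_Q(0))$.
\end{itemize}
Their sum is at least $\cG$. A bond receives a bounded number of factors $\kappa$, with sum $\kappa_b(t)$. A jump changes $\ell^2m_Q$ by an amount $\pm\theta_b(t)$ with $|\theta_b|\le C/\ell$.

We obtain the trace over $\mathcal K$ of a time-ordered product, with piecewise constant generators $G(t)$. The Trotter formula and H\"older's inequality give $\|e^{-sG}\|_p\le\|e^{-s\,{\rm Re}\,G}\|_p$ for Schatten norms. A second use of H\"older's inequality yields
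\begin{equation}\label{holder}
\log Z_N(\cD)\le-\cG+\frac1\beta\int_0^\beta\log\Tr_{\mathcal K}e^{-\beta H(t)}\,dt,\qquad H(t)={\rm Re}\,G(t).
\end{equation}
In $H(t)$ the hopping is multiplied by $e^{\kappa_b}\cosh\theta_b$ and the diagonal term by $1-\kappa_b$. Since $\pm q\sj_b\le\sd_b$,
\begin{equation}\label{pert}
H(t)\ge H^X-C\sum_b(\kappa_b+\theta_b^2)\,\sd_b .
\end{equation}

\section{Bound on the probability of a contour}

\begin{theorem}\label{peierls}
The probability of a contour with data $\cD$ is at most $e^{-c\cG'}$. Consequently, every block is good with label 0 with probability at least $1-e^{-cL}$, uniformly in $\Lambda$.
\end{theorem}

Fix $t$, and let $\Gamma$ be the Gibbs state of $H(t)$ on $\mathcal K$. Expectations in this section refer to $\Gamma$. We first bound the free energy over the contour. Then we choose a cut, and finally we construct a trial state for $Z_N^\flat$.

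\subsection{The cost of a step}

Let $Q\subset B\subset\gamma^2\cap\Lambda$, with $B$ not tall. Split the sticks of $Q$ at the planes outside the essential bands of $B$, and at the planes next to the essential neutral bands of its hairy neighbours. These planes are frozen over all of $B$. So there is no antikink piece. There is one kink piece, and the others are neutral.

Let $H_Q^{\rm kink}$ be the energy of the kink piece. Let $H_Q^{\rm rest}$ be the energy of all other bonds touching $Q$. Define the \emph{excess}
\[
\cE_Q=\big(\beta\av{H_Q^{\rm kink}}-6\Sigma\big)_++\beta\av{H_Q^{\rm rest}} .
\]
In a tall block, count all the energy as $H_Q^{\rm rest}$. Outside $\Lambda$ put $\cE_Q=0$. We write $\cE(S)=\sum_{Q\subset S}\cE_Q$. Let $V_Q=V(\hat m_Q)$ if $Q\subset\hat B$ for a stepped block $B\subset\gamma$, and $V_Q=0$ otherwise.

For the kink piece, Theorem \ref{upper} with $\beta'=\beta$ and with $\beta'=\beta/2$ gives
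\[
\Ent-\beta\av{H_Q^{\rm kink}}\le\min\Big\{(1+C\eps-cV_Q)\Sigma,\ 3\Sigma-\tfrac\beta2\av{H_Q^{\rm kink}}\Big\}.
\]
Here we used \eqref{static} if $V_Q\ne0$, in which case there is only one piece.

By Lemma \ref{basic}(b), the logarithm of the partition function of the neutral pieces at $\beta/2$ is negligible. A stick in a tall block has at most $C\cA_B$ free sites. By the same lemma, the logarithm of its partition function at $\beta/2$ is at most $\xi+C\log\cA_B+e^{-c\beta}\cA_B$. Summed over $B$, this is at most $\kappa\lfloor\cA_B\rfloor/4$ if $\kappa C_0$ is large.

Let $R$ be a union of cells with $\gamma\subset R\subset\gamma^2$, of which $\#R$ lie in $\Lambda$. Let $\bar H_R$ be the energy of all bonds touching $R$. Subadditivity of the entropy gives
\begin{equation}\label{inside}
\Ent(\Gamma_R)-\beta\av{\bar H_R}\le(1+C\eps)\Sigma\,\#R-c\Sigma\sum_QV_Q-\tfrac12\cE(R)+\tfrac14\cG .
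\end{equation}

Next apply Lemma \ref{basic}(b) to \eqref{pert}. Use $\beta\av{H^{\rm kink}_Q}\le\cE_Q+6\Sigma$. In the bands of a hairy block only $H^{\rm rest}$ occurs, and there is no term $q^2$. We find
\begin{equation}\label{pert2}
\beta\av{H^X-H(t)}\le C\kappa\,\cE(\gamma)+\beta\pi(t).
\end{equation}
Here $\pi(t)$ is the sum of $C\kappa q^2|B^*|$ for each tall block, $C\kappa q^2\ell^2$ for each storm in progress, and $C$ for each drifting block. So $\int_0^\beta\pi(t)\,dt\le\cG/4$ if $C_0$ is large.

\begin{lemma}\label{step}
If $B\subset\gamma$ is stepped, then $\sum_{Q\subset\hat B}(\Sigma V_Q+\cE_Q)\ge cL$.
\end{lemma}

\begin{proof}
We have $\Sigma J^2\ge cML$. So the claim holds if $\sum V_Q>\delta_1J^2$, provided that $M\delta_1\ge1$. Otherwise at least $J/100$ rows or columns are not clean. It suffices to show that each contributes at least $c\ell$. This is clear if all its $\hat m_Q$ are at distance at least $0.1$ from $\Z$.

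In the remaining case, the numbers $y_i=\av{m_{Q_i}}$ along the row pass from distance less than $0.11$ to distance more than $0.19$ from some integer. Let $\Delta_i=\min(|y_i-y_{i+1}|,\frac12)$. By Lemma \ref{grad} and \eqref{static},
\[
c\,\xi\Delta_i^2\le\cE_{Q_i}+\cE_{Q_{i+1}}+13\Sigma .
\]
If some $\Delta_i\ge0.01$, the excess is at least $c\xi\gg\ell$. Otherwise the increments that start at distance between $0.11$ and $0.19$ have sum at least $0.06$. For these, $V_{Q_i}\ge c$. Hence
\[
\Sigma V_{Q_i}+\cE_{Q_i}+\cE_{Q_{i+1}}\ge c(\Sigma+\xi\Delta_i^2)\ge c\sqrt{\Sigma\xi}\,\Delta_i\ge c\ell\Delta_i .\qedhere
\]
\end{proof}

\subsection{The choice of the cut}

Let $B$ be a boundary block. For $J/4\le j\le3J/4$, enlarge $B$ by $j$ cells on each side. The \emph{strip} of this square consists of the cells within five cells of its boundary. For at least $J/4$ values of $j$, the rows and columns that form the strip are clean.

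From these values form groups numbered $0\le n\le g$, in increasing order and separated by gaps of at least 10. We can give the $n$th group at least $cJ/(n+1)^2$ elements. Let $\cE_n$ be the excess in the union of the squares and strips of the $n$th group. Since $\cE_n\le\beta^C$, there is a least $n$ with $\cE_n\le A4^nL$. Put
\[
\Theta=\max(5\ell,\ \theta\xi4^{-n}).
\]
The \emph{zone} of a square is its strip together with its cells within distance $3\Theta$ of its boundary. By averaging over the $n$th group we find a square $R_B$ such that
\begin{equation}\label{slice}
\begin{gathered}
\cE({\rm strip})\le C(n+1)^2\frac\ell L\cE_n,\qquad
\cE({\rm zone})\le C(n+1)^2\frac\Theta L\cE_n,\\
\sum_{\rm zone}V(\hat m_Q)\le C(n+1)^2\frac\Theta L\delta_1J^2 .
\end{gathered}
\end{equation}
If $n\ge1$, then also $\cE(R_B)>A4^{n-1}L$.

Let $R=\gamma\cup\bigcup_BR_B$. Its boundary is the \emph{cut}, and it lies in the boundaries of the squares $R_B$. The cells near the cut are calm or outside $\Lambda$. Their heights are within $0.21$ of the label of the adjacent component.

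\subsection{The cost of the cut}

Write $H^X=\bar H_R+H^X_{R^c}$, and fix a small absolute constant $\eps_1$.

\begin{lemma}\label{cut}
There is a measurement on $R$, with conditional states $\Gamma_\omega$ on $R^c$, such that
\[
\Ex\Ent(\Gamma_\omega)-\beta\av{H^X_{R^c}}+(1-C\eps)\Sigma\,\#R\le\log Z_N^\flat+\eps_1\big(L|\gamma|+\cE(R)\big).
\]
\end{lemma}

\begin{proof}
Near each part of the cut, we count planes from the label of the adjacent component. Over $\gamma^6\setminus R$ we enlarge the Hilbert space to the planes $|l|\le\beta^5$, which contain the essential bands. In this proof flips refer to the states $\bar\Omega_z$. Put $w=\beta^{0.45}$ and $W=\beta^{0.2}$.

\emph{Step 1: the measurement.} Cover the cut by disjoint boxes $\bx$ of side $w$, from a grid placed so that the cut runs through their centres.

Let $\bx\subset\Lambda$. Take as probe a square of side $w/8$ in the middle of a quadrant of $\bx$ contained in $R$, and measure $z$ by Lemma \ref{frame}. If $|\mu(z)|>Y/2$, replace $z$ by 1 and call the box \emph{hot}. Otherwise measure the flips in all sticks of $\bx\cap R$ within distance $3W$ of the cut. Call the box hot if their number $n'$ exceeds $g$, and \emph{cold} otherwise. Boxes not contained in $\Lambda$ are hot and have $z=1$. Finally, measure $m_Q$ in all cells of $R$ that lie in a zone. These measurements involve disjoint sticks.

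For any stick $u'$ outside the probe and any outcome with $|\mu(z)|>Y/2$,
\begin{equation}\label{repl}
1[f_{u'}<Y/10]\le2\sum_{|l|\le Y}n^z_{u',l},
\end{equation}
because the event on the left has negligible probability when these flips are absent. Let $H_\bx^+$ be the energy of the cells within distance $3\ell$ of $\bx$, and put
\[
\mathsf n=K^C\big(w^{-2}+\av{H^+_\bx}\big).
\]
By Lemmas \ref{frame} and \ref{far} and \eqref{repl}, $\mathsf n$ bounds the probability of replacement. It also bounds the mean number of flips in any stick outside the probe, in the cells within distance $2\ell$ of $\bx$.

If $\bx$ is not contained in $\Lambda$, exchange a stick with one outside $\Lambda$. Lemma \ref{basic}(a) then bounds its mean number of flips by $g\av{H_\bx}$ for sticks in $\bx$, and by $\mathsf n$ for those nearby.

\emph{Step 2: damping.} In a cold box put $\alpha(u)=\min(1,\dist(u,R)/W)$. In a hot box put $\alpha=1$ off $R$. At each site of $\bx\setminus R$ apply the channel with Kraus operators
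\[
1-n_x^z+\alpha n_x^z,\qquad\sqrt{1-\alpha^2}\,\sigma_x^- .
\]
Put the sticks of $\bx\cap R$ next to the cut in the state $\bar\Omega_z$, which corresponds to $\alpha=0$. We bound the increase of energy, counting the bonds across the cut.

In the basis of flips, $\psi_q$ has no component without flips. Applying the Kraus operators to it shows that the dual channel maps $h_b$ to at most
\[
3h_b+C(\alpha(x)-\alpha(y))^2(n^z_x+n^z_y)+Cn^z_xn^z_y
\]
for a bond inside a box. For a bond across the cut, with $x\notin R$, the bound is $C\alpha(x)^2n_x^z$.

In a cold box the gradient terms have total mean at most $C(w/W)\mathsf n$. For the last term, use \eqref{transfer} to move $x$ to a measured site $x'$ in its plane. Average $x'$ over a nearby square of side $W$. This gives
\[
n^z_xn^z_y1[n'\le g]\le4\,\overline{\sw_{xx'}}+2(g+1)W^{-2}n^z_y .
\]
The total mean is at most $CgW^2\av{H_\bx}+Cg(w/W)\mathsf n$. There are $CW$ pairs of adjacent sticks in different boxes with one of them damped. Their energy is bounded by the flips relative to the two values of $z$, so they cost at most $CW$ times the values of $\mathsf n$.

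In a hot box $\bx\subset\Lambda$ we pay for the flips in the sticks $u$ along the cut. Pair each $u$ with another such stick $u'$. Their mean contribution is at most $\av{f_u}+C\av{f_{u'}}+\av O$, where $O$ is the effect
\[
O=\int E_z\otimes1[\text{hot}]\;1[f_{u'}<Y/10]\sum_{|l|\le Y}n^z_{u,l}.
\]
By \eqref{fr1} and \eqref{repl}, $O\le K^C(w^{-2}+H_\bx)$.

The expectation of $O$ is negligible in every $\Omega_{z'}$. If $|\mu(z')|>0.45Y$, the second indicator has negligible mean. Otherwise the last claim of Lemma \ref{frame} shows that $z$ is not replaced. It also shows that the $CwWY$ measured sites with $|l|\le Y$ are flipped independently, with probabilities at most $Cg^2/w^2$. So the box is cold, except with negligible probability. Lemma \ref{basic}(d) now gives $O\le K^CH_\bx$. The term $w^{-2}$ has disappeared.

The environment of the channel contains at most as many flips as the damped sites. So the mean entropy drops by at most $g(1+CwW\mathsf n)$ per box.

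Now sum over the $CL/w$ boxes on the boundary of one square $R_B$, using Lemma \ref{far} for the $f_u$. The terms $w^{-2}$ in $\mathsf n$ give $LK^C\beta^{1+0.25-1.35}=o(L)$, after multiplication by $\beta$. The remaining terms are multiples of the energy in the strip. Their coefficients are at most $K^C\beta^{0.3}$, $CgW^2$, $K^Cw$ and $Cgr$. So the total loss in $\Ent-\beta\av H$ is at most
\begin{equation}\label{loss}
o(L)+Cgr\,\beta\av{H_{\rm strip}}\le o(L)+Cgr\big(\cE({\rm strip})+C\Sigma J\big)=o(L+\cE_n).
\end{equation}
Here we used \eqref{slice} and $r/J\le C_q/K$.

\emph{Step 3: removing the phases and shifting.} For each outcome, the damped state is a trial state on $R^c$ with boundary condition $\bar\Omega_z$ along each box. So its value of $\Ent-\beta\av H$ is at most the logarithm of the corresponding partition function. Replace every $z$ by $|z|=e^{t_\bx}$. This replaces the weight of each trajectory by its modulus, and can only increase the partition function.

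The parts of $R^c$ in different components of the complement of $\gamma$ do not interact. We shift each down by its label, which leaves its partition function unchanged. All labels are now 0, and it remains to fill $R$.

\emph{Step 4: the collar.} Let $G$ be a 1-periodic Lipschitz function such that $m(e^{G(m)})=m$ for $|m|\le0.3$. By \eqref{mz} its Lipschitz constant can be taken independent of $q$. Then $G^2\le CV$. Put
\[
\phi=\min_B\min\big(1,(2-\dist(\cdot,R_B^c)/\Theta_B)_+\big),
\]
where $\Theta_B$ is the value of $\Theta$ for $B$, and set $\phi=0$ on $\gamma$. This function is continuous. It equals 1 near the cut, and its support in $R$ lies in the zones.

At a corner of a cell of $R$, let $t_1$ be $\phi$ times the average of $G(m_Q)$ over the cells of $R$ with this corner. Put $t_1=0$ at corners not in the interior of $\Lambda$, and interpolate bilinearly. On $\bx\cap R$ put
\[
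t=t_1+\frac{d_1}{d_1+d_2}\,(t_\bx-t_1),
\]
where $d_1$ is the distance to the complement of $\bx$, and $d_2$ is the distance to the sticks of $R$ next to the cut. Elsewhere put $t=t_1$. Thus $t=t_\bx$ next to the cut, and $t=0$ outside $\Lambda$.

The \emph{collar} is the union of the cells of $R$ on which $\phi$ does not vanish identically. Freeze each of its sticks in $\bar\Omega_{e^{t(u)}}$. Treat the other cells of $R\cap\Lambda$ as in Theorem \ref{lower}. Together with Step 3 this defines a subspace of the Hilbert space of $Z_N^\flat$, and hence a lower bound for $Z_N^\flat$.

The energy between adjacent frozen sticks with parameters $t,t'$ is
\[
q^2(1-e^{t'-t})^2\sum_l\rho_l(t)\big(1-\rho_{l+1}(t')\big).
\]
This is at most $Cq^2|t-t'|^2$ if $|t-t'|\le1$, and at most $C_q|t-t'|^2$ always. So the energy of the collar is at most $Cq^2\sum|\nabla t_1|^2$, plus $g\max_\bx|t_\bx-t_1|^2$ for each box. We used that $d_1/(d_1+d_2)$ has Dirichlet energy $O(\log w)$.

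The mean of $\max_\bx|t_\bx-t_1|^2$ is at most $K^C\mathsf n$. This follows from the claim about heights in Lemma \ref{frame}, from Lemma \ref{far}, and, near the boundary of $\Lambda$, from Lemma \ref{grad}. These terms are therefore covered by \eqref{loss}.

Each zone has at most $CL\Theta/\ell^2$ cells. Omitting their terms $\Sigma$ costs at most $C\theta L$. By Lemma \ref{grad}, the variation of $G(m_Q)$ contributes at most $C\cE({\rm zone})+C\theta L$ to the mean of $\xi\sum|\nabla t_1|^2$. By \eqref{static} and \eqref{slice}, the variation of $\phi$ contributes at most
\[
C\frac{\xi L}{\Theta}\min\big(1,(n+1)^2\delta_1+o(1)\big)\le\frac{C4^nL}\theta\min\big(1,(n+1)^2\delta_1+o(1)\big).
\]

We add these errors and \eqref{loss}, and use \eqref{slice}. For $n=0$ the total for $B$ is at most
\[
C\big(\theta+\delta_1/\theta+A/M+o(1)\big)L .
\]
For $n\ge1$, since $A4^nL<4\cE(R_B)$, it is at most
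\[
C\big(\theta+1/(\theta A)+1/M+o(1)\big)\cE(R_B).
\]
There are at most $8|\gamma|$ boundary blocks, and the squares $R_B$ have bounded overlap. The lemma follows by our order of choosing the parameters.
\end{proof}

\subsection{Proof of Theorem \ref{peierls} and of the Main Result}

Measuring a subsystem cannot decrease the conditional entropy of the rest. Hence $\Ent(\Gamma)\le\Ent(\Gamma_R)+\Ex\Ent(\Gamma_\omega)$. Insert this in the identity
\[
\log\Tr_{\mathcal K}e^{-\beta H(t)}=\Ent(\Gamma)-\beta\av{H(t)},
\]
and use \eqref{inside}, \eqref{pert2} and Lemma \ref{cut}. Since $\Sigma\,\#R\le CML|\gamma|$, we obtain
\begin{align*}
\log\Tr_{\mathcal K}e^{-\beta H(t)}\le{}&\log Z_N^\flat+(C\eps M+\eps_1)L|\gamma|+\tfrac14\cG+\beta\pi(t)\\
&-c\Sigma\sum_QV_Q-\big(\tfrac12-C\kappa-\eps_1\big)\cE(R).
\end{align*}
For small $\kappa$ and $\eps_1$, Lemma \ref{step} bounds the second line by $-cL\,\#\{\text{stepped}\}$. The resulting inequality no longer refers to $\Gamma$ or $R$. By \eqref{holder},
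\[
\log\frac{Z_N(\cD)}{Z_N^\flat}\le-\tfrac12\cG-cL\,\#\{\text{stepped}\}+(C\eps M+\eps_1)L|\gamma| .
\]
Recall that $\cG'\ge cL|\gamma|$. If $\eps_1$ and $\eps M$ are small, the right side is at most $-c\cG'$. Lemmas \ref{bulk} and \ref{count} now prove Theorem \ref{peierls}.

Over a good block with label 0, the trajectory $\eta^{\cI}$ equals $\eta^0$ for $|l|>\beta^4$. By \eqref{poly}, a given site is enclosed by a bubble with probability at most $e^{-\beta/5}$. Since $L\ge cq^2\beta$, the bounds \eqref{main} hold in the limit $N\to\infty$, uniformly in $\Lambda$.

Every weak$^*$ limit point as $\Lambda\nearrow\Z^2$ is a KMS state for \eqref{xxz}, since the boundary terms are supported at the boundary \cite[Section 6.2.2]{BR}. The KMS states satisfying \eqref{main} form a compact convex set, invariant under translations parallel to the planes. Averaging over these translations gives an invariant element. This proves the Main Result.\hfill$\Box$

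\section{Results from the exclusion process in one plane}

\subsection{The effective rates}

The edge $e=\{0,v_i\}$ lies in two triangles. Their third vertices are $x_+=-v_{i+1}$ and $x_-=-v_{i+2}$, with indices modulo 3. The first triangle has a common neighbour in the plane above, and the second in the plane below. Define
\[
c^0_e=\frac1{3-\eta_{x_+}}+\frac1{2+\eta_{x_-}}=\frac56\Big(1+\frac{\eta_{x_+}-\eta_{x_-}}5\Big).
\]
Let $c^1_e$ be the same sum with two restrictions. The first term is kept only if all upper neighbours of the first triangle are empty. The second is kept only if all lower neighbours of the second triangle are occupied. Neither rate depends on the two sites of $e$.

The energy of a vector $\psi$ is $\sum_\zeta\sum_b|\psi(\zeta)-q\psi(\zeta^b)|^2$. Here $\zeta$ runs over configurations, $b$ runs over the antikinks of $\zeta$, and $\zeta^b$ is the result of the jump along $b$. Suppose that a connected component of the antikinks of $\zeta$ is a star of $k$ bonds with a common endpoint. Its contribution is at least
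\begin{equation}\label{star}
\frac{q^2}k\sum_{\{b,b'\}}|\psi(\zeta^b)-\psi(\zeta^{b'})|^2,
\end{equation}
with equality if $\psi(\zeta)$ is the mean of the $q\psi(\zeta^b)$.

The configurations $\zeta^b$ and $\zeta^{b'}$ differ by an exchange along an edge. Under the first restriction above, such an exchange arises from a star with upper centre and $k=3-\eta_{x_+}$. Under the second, it arises from a star with lower centre and $k=2+\eta_{x_-}$. Hence $H_S\ge q^2\sum c^1_e\sw_e$, summed over the edges away from the boundary of $S$. With Lemma \ref{basic}(a),
\begin{equation}\label{eff}
H_S\ge q^2\sum_ec_e\sw_e,\qquad c_e=(1-\eps')c^1_e+\eps'/8,\qquad 0<\eps'<1 .
\end{equation}

\subsection{The diffusion coefficient}

Give a plane the Bernoulli measure of density $\nu=\sin^2(\alpha/2)$. We use the orthonormal basis $\ket A$ of flips, in which
\[
\eta_x=\nu+\tfrac12\sin\alpha\,(\sigma^+_x+\sigma_x^-)+\cos\alpha\;n_x .
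\]
We have $\sw_e=\partial_e^*\partial_e$. Here, for $e=\{x,x'\}$, the operator $\partial_e$ maps $\sum\hat f(A)\ket A$ to the vector on the other sites with coefficients $\hat f(A\cup x')-\hat f(A\cup x)$.

Let $\mathcal F$ be the space of triples $\omega=(\omega_i)$, where $\omega_i$ is a vector on the sites off $\{0,v_i\}$. Let $G_n$ be the graph whose vertices are the $n$-point sets modulo translations, and whose edges move one point along an edge of the plane. Then $\mathcal F=\bigoplus_{n\ge1}\ell^2(\text{edges of }G_n)$, independently of $\nu$.

For a local vector $f$, applying the three operators $\partial_e$ to the formal sum of its translates gives a graph gradient. Let $\mathcal F_0$ be the closure of these gradients. It has no component with $n=1$. For $p\in\R^2$ let $\omega^p=(p\cdot v_i)_i$, which belongs to the component $n=1$. Define
\begin{equation}\label{GK}
D(\nu)|p|_*^2=\min_{\omega\in\mathcal F_0}\big\langle\omega^p+\omega,\ c^0(\omega^p+\omega)\big\rangle .
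\end{equation}
The right side is a multiple of $|p|_*^2$, by invariance under the rotation that permutes the $v_i$. The function $D$ is continuous, and lies between $2/3$ and 1. Exchanging particles with holes and reflecting $u\mapsto-u$ preserves $c^0$. So $D(\nu)=D(1-\nu)$.

\begin{lemma}
$D(\nu)\ge D(\frac12)+c(\nu-\frac12)^2$ for $0\le\nu\le1$.
\end{lemma}

\begin{proof}
Let $T_\alpha=\eta_{x_+}-\eta_{x_-}$, acting on $\mathcal F$. It is a trigonometric polynomial of degree one in $\alpha$, and has norm at most 1 for all real $\alpha$. Let $\mathsf Q$ project onto $\mathcal F_0$, and take $|p|_*=1$. We have $\av{\omega^p,T_\alpha\omega^p}=0$ and $\mathsf QT_\alpha\omega^p=\sin\alpha\,\omega'$, with $\omega'$ independent of $\alpha$. Hence
\[
\frac65D(\nu)=1-\frac{\|\omega'\|^2}{25}\sin^2\alpha\;F(\alpha),\qquad
F(\alpha)=\|\omega'\|^{-2}\big\langle\omega',(1+\tfrac15\mathsf QT_\alpha\mathsf Q)^{-1}\omega'\big\rangle .
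\]
To see that $\omega'\ne0$, pair $T_\alpha\omega^p$ with the gradient of the indicator of the vertex $\{0,v_3\}$ of $G_2$. The result is $\sin\alpha\;p\cdot(v_1-v_2)$, which is nonzero for a suitable $p$.

Clearly $F\ge5/6$. The $k$th term of its Neumann series is a trigonometric polynomial of degree $k$ bounded by $5^{-k}$. Bernstein's inequality gives $|F''|\le\sum_kk^25^{-k}=15/32$. By symmetry $F'(\pi/2)=0$. So for $\alpha=\pi/2+s$ with $|s|\le\pi/2$,
\[
\sin^2\alpha\;F(\alpha)\le F(\pi/2)\,e^{-s^2}\big(1+\tfrac9{32}s^2\big)\le F(\pi/2)\,e^{-23s^2/32}.
\]
Since $|\nu-\frac12|\le|s|/2$, the lemma follows.
\end{proof}

\subsection{Local approximations of the minimizer}

\begin{lemma}\label{flows}
Given $\eps$, there are $\eps'>0$ and a finite set $U$ of sites in the planes $l-1,l,l+1$ with the following property for small $q$. Let $z>0$ and $\rho_{l+1}+1-\rho_{l-1}\le2\sqrt q$. Then there are real vectors $\gamma^i=\sum_A\hat\gamma^i(A)\ket A$ on $U$, $i=1,2$, where $A$ runs over nonempty subsets of plane $l$. Their coefficients are bounded in terms of $\eps$, and:
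\begin{itemize}
\item[(i)] $\sum_u\hat\gamma^i(A+u)=0$ for every $A$;
\item[(ii)] $\sum_i\big(\sum_u\hat\gamma^i(\{u\})\,u\cdot p\big)^2=|p|_*^2$ for every $p$;
\item[(iii)] $(D(\rho_l)-\eps)\sum_i\ket{\gamma^i}\bra{\gamma^i}\le\sum_{e}c_e\sw_e$, summed over the three edges $\{0,v_j\}$, with $c_e$ from \eqref{eff}.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\omega$ be the minimizer in \eqref{GK} and put $j^p=c^0(\omega^p+\omega)/D(\nu)$. This flow is linear in $p$ and orthogonal to $\mathcal F_0$. It satisfies
\[
\av{j^p,\omega^{p'}}=\av{p,p'}_*,\qquad\av{j^p,(c^0)^{-1}j^p}=|p|_*^2/D(\nu).
\]
For $n\ge2$ its component on $G_n$ is a square-summable flow without divergence. Such flows are limits of finitely supported ones if the graph has no nonconstant harmonic function of finite energy \cite[Chapter 9]{LP}.

Such a function on $G_n$ would lift to the finite cover in which the points are labelled. This cover is roughly isometric to $\Z^{2n-2}$, because in two dimensions nearby labelled points can be rearranged in a bounded number of moves. The lattice $\Z^{2n-2}$ has no such function. By Soardi's theorem \cite{Soa}, this property is preserved by rough isometries of connected graphs of bounded degree.

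So we may replace $j^p$ by a finitely supported flow without divergence, still linear in $p$. We keep the component $n=1$ and increase $\av{j^p,(c^0)^{-1}j^p}$ by an arbitrarily small multiple of $|p|_*^2$. By continuity and compactness, finitely many such flows suffice for all $\nu$. Let $U$ contain their supports, the three edges, and the sites on which the rates $c_e$ depend.

Take $\nu=\rho_l$, and regard $j^p$ as having no flips in the other planes. In $\Omega_z$ the restrictions in $c^1_e$ fail with probability $O(\sqrt q)$, independently of plane $l$. Choose first $\eps'$ and then $q$ small. Then $\av{j^p,c^{-1}j^p}\le|p|_*^2/(D(\rho_l)-\eps)$.

Put $\gamma^p=\sum_e\partial_e^*j^p_e$, and let $\gamma^1,\gamma^2$ correspond to an orthonormal basis for $|\cdot|_*$. Property (i) is the absence of divergence. Property (ii) follows from $\av{j^p,\omega^{p'}}=\av{p,p'}_*$. The Schwarz inequality gives
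\[
|\av{\gamma^p,\psi}|^2\le\av{j^p,c^{-1}j^p}\sum_e\av{\psi,c_e\sw_e\psi}.
\]
Maximizing over $|p|_*=1$ for real $\psi$ gives (iii), since all the operators are real.
\end{proof}

\begin{lemma}\label{corr}
Let $z=1$, let $\chi=\sum_l\chi_l$, and let $q$ be small given $\eps$. There is a local $\R^2$-valued function $F_0$ of mean zero, with translates $F_u$, such that the formal sum $f_p=\sum_u(p\cdot u\,m_u+p\cdot F_u)$ satisfies
\[
\sum_b\Ex\big[\sk_b(\nabla_bf_p)^2\big]\le\chi\big(D(\tfrac12)+\eps\big)|p|_*^2 .
\]
The sum is over the bonds whose lower end lies in one stick.
\end{lemma}

\begin{proof}
Start with the configurations in which the planes below 0 are full and those above 0 are empty. There we take $F_0$ to be $\sqrt{\chi_0}$ times a local function of plane 0 whose gradient nearly attains \eqref{GK} at $\nu=\frac12$.

One jump from such a configuration leads to a configuration $\zeta$ with one particle in plane 1 or one hole in plane $-1$. Its antikinks form a star. We want $f_p(\zeta)$ to be the mean of $f_p(\zeta^b)$ over this star. This is achieved by adding to $F_0$ the products of $\eta_{0,1}$ and of $1-\eta_{0,-1}$ with suitable local functions of plane 0. We then subtract the mean of $F_0$.

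For these jumps \eqref{star} is an equality. Their contribution is $\chi_0$ times the quadratic form in \eqref{GK}. All other terms require a local deviation from $\eta^0$ in a plane $l\ne0$, and their total probability is $O(q^2)$. The increments $\nabla_bf_p$ are bounded in terms of $\eps$, and $\chi\ge\chi_0=\frac14$. This proves the lemma for small $q$.
\end{proof}

\end{document}
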